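\documentclass[a4paper,11pt]{amsproc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{geometry}

\theoremstyle{plain}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Question}[Theorem]{Question}

\newcommand{\F}{\mathbb{F}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\PG}{\mathrm{PG}}
\newcommand{\bV}{\mathbf{V}}
\newcommand{\eps}{\varepsilon}
\newcommand{\spn}[1]{\langle #1\rangle}

\title[A polynomial bound for vector space Ramsey numbers]{A polynomial bound for multicolor vector space Ramsey numbers over the binary field}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the binary vector space Ramsey number $R_2(t;k)$ grows polynomially in the number of colors $k$, for every fixed $t$.
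More precisely, there is an absolute constant $C$ such that
\[R_2(t;k)\le k^{t^{Ct^2}}\qquad\text{for all } t,k\ge 2.\]
The best previous bound for fixed $t$, due to Bishnoi and Kucheriya, is a tower of height $2^{t-1}-1$.
For two colors, our bound replaces a tower of height $t$ by a double exponential.
It also shows that $n^{\Omega_t(1)}$ colors are needed to color $\PG(n-1,2)$ without monochromatic $(t-1)$-flats.
The proof is a density increment argument carried out on families of subspaces.
\end{abstract}

\maketitle

\section{Introduction}

The vector space Ramsey number $R_q(t;k)$ is the smallest $n$ for which every $k$-coloring of the points of the projective space $\PG(n-1,q)$ has a monochromatic $(t-1)$-flat.
When $q=2$, this means that we color the nonzero vectors of $\F_2^n$ and look for a $t$-dimensional subspace whose nonzero vectors share a color.
All logarithms in this paper have base two.

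These numbers are finite by a theorem of Graham, Leeb, and Rothschild~\cite{GLR}.
Taylor's bound for the disjoint unions theorem~\cite{Taylor} shows that $R_2(t;k)$ is at most a tower of height $2k(t-1)$, and Frederickson and Yepremyan~\cite{FY} reduced the height to $(k-1)(t-1)+1$.
Bishnoi and Kucheriya~\cite{BK} used simplex codes and hypergraph Ramsey numbers to obtain a height that depends only on $t$:
\[R_2(t;k)\le \mathrm{twr}_{2^{t-1}-1}(c_tk\log k),\]
where $\mathrm{twr}_1(x)=x$ and $\mathrm{twr}_{i+1}(x)=2^{\mathrm{twr}_i(x)}$.
For $t=2$ this is the bound $O(k\log k)$ given by Schur's argument, but for $t=3$ it is already doubly exponential.
The known lower bounds are linear in $k$ for fixed $t$~\cite{BCR}, and of order $2^t/t$ for two colors (see~\cite{FY}).
We show that the growth in $k$ is polynomial for every $t$.

\begin{Theorem}\label{thm:main}
There is an absolute constant $C$ such that, for all $t,k\ge2$,
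\[R_2(t;k)\le k^{t^{Ct^2}}.\]
\end{Theorem}

This improves the bound of~\cite{BK} for every $t\ge3$, and with the linear lower bound it gives $R_2(t;k)=k^{\Theta_t(1)}$.
It also gives $R_2(t;2)\le 2^{2^{O(t^2\log t)}}$, where only towers of unbounded height were known.

We deduce Theorem~\ref{thm:main} by induction on $t$ from the following statement about a single dense set.

\begin{Proposition}\label{prop:key}
There is an absolute constant $C\in\mathbb{N}$ with the following property.
Let $1\le d\le m\le L$ be integers with $L\ge2$, and put $K=L^{(2d)^{Cd}}$.
Let $G$ be a finite vector space over $\F_2$, let $B\subseteq G$ have density at least $2^{-L}$, and let $Z\subseteq G$ contain $0$ and have density at most $2^{-m-3}$ in every affine subspace of codimension at most $K$.
Then $G$ has an $m$-dimensional subspace $W$ such that $W\cap Z=\{0\}$ and every $d$-dimensional subspace of $W$ has a translate contained in $B$.
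\end{Proposition}

For $d=1$ the last condition says that $W\subseteq B+B$.
Hunter and Pohoata~\cite{HP} found such subspaces using the work of Kelley and Meka~\cite{KM}, and applied them to off-diagonal vector space Ramsey numbers.
The iteration over color classes that leads from Proposition~\ref{prop:key} to Theorem~\ref{thm:main} follows an idea of Shkredov (see~\cite{SandersBoot}) and of Chapman and Prendiville~\cite{CP}.
It is also used in~\cite{HP}, and by Sanders~\cite{SandersBoot} in his doubly exponential bound for Rado's theorem over the integers.
The new part of our work is the case $d\ge2$ of the proposition.
Its proof does not use the inverse theory of the Gowers norms (for which see~\cite{Milicevic}).

Following~\cite{BCR}, let $\chi_2(t;n)$ be the least number of colors in a coloring of $\PG(n-1,2)$ with no monochromatic $(t-1)$-flat.
Since $n<R_2(t;\chi_2(t;n))$, Theorem~\ref{thm:main} replaces the iterated logarithms in the lower bound of~\cite{BK} by a power of $n$.

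\begin{Theorem}
There is an absolute constant $C$ such that $\chi_2(t;n)\ge n^{t^{-Ct^2}}$ for all $n\ge t\ge2$.
\end{Theorem}

Section~\ref{sec2} contains the lemmas on positive definite functions that we need.
Proposition~\ref{prop:key} and Theorem~\ref{thm:main} are proved in Section~\ref{sec3}.
In Section~\ref{sec4} we answer a question of~\cite{BK} about $\F_3$ and discuss what remains open.

\section{Background and useful lemmas}\label{sec2}

In this section $H$ is a finite vector space over $\F_2$.
Averages and probabilities over finite sets are uniform, $\E_XF$ is the average of $F$ over $X$, and $f*g(h)=\E_xf(x)g(x+h)$.

Fix $d\ge1$.
For $s\ge2$, we write $s^*$ for a positive quantity that is at most $s^{(2d)^{Cd}}$, where $C$ is an absolute constant that may change between occurrences.
Thus $(s^*)^*\le s^*$, and applying a map $s\mapsto s^{O(d)}$ at most $d$ times gives $s^*$.
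All constants implied by $O(\cdot)$ in the proofs are absolute.

A function $f:H\to\mathbb{R}$ is \emph{positive definite} if it is a nonnegative linear combination of the characters $x\mapsto(-1)^{\xi(x)}$, where $\xi$ is a linear functional.
We call a function of several variables positive definite if it is so in each variable, whenever the other variables are fixed.
This property is preserved by products, nonnegative linear combinations, exponentiation, restriction to subspaces, and averaging out a variable.
We will often use the following facts about positive definite functions $F$ and $F'$.
\begin{enumerate}
\item[(P1)] If $\bV=V_1\times\dots\times V_d$ is a product of subspaces, then $\E_{v\in\bV}F(h+v)\le\E_{\bV}F$ for every $h$.
In particular, $\E_{\bV}F$ does not decrease when the $V_i$ are replaced by smaller subspaces.
\item[(P2)] $\E(FF')\ge(\E F)(\E F')$.
\end{enumerate}
In one variable both follow by expanding in characters, and the general case follows by treating one variable at a time.
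Property (P2) is an analog of Lovett's correlation inequality for common roots of tensors~\cite{Lovett}.

A \emph{gauge} is a positive definite function $\Psi:H^d\to[0,1]$ that satisfies
\begin{equation}\label{eq:gauge}
\Psi(\dots,x+y,\dots)\ge\Psi(\dots,x,\dots)\,\Psi(\dots,y,\dots)
\end{equation}
in each variable.
An example is the indicator function of the common zeros of some multilinear forms.
By (P2), fixing some variables of a gauge and averaging others over a subspace gives a gauge in the remaining variables.
Our gauges come from the following construction.

\begin{Lemma}\label{lem:defect}
Let $F:H^d\to[0,1]$ be positive definite, let $\bV=V_1\times\dots\times V_d$ be a product of subspaces, and put
\[\rho_{\bV}(h)=\E_{v\in\bV}\big(F(v)-F(h+v)\big).\]
\begin{enumerate}
\item[(a)] The function $\rho_{\bV}$ is nonnegative. In each variable it is subadditive and is minimized at $0$. For every $\lambda>0$, the function $2^{-\lambda\rho_{\bV}}$ is a gauge.
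\item[(b)] Every subspace $Y$ satisfies $\E_{Y^d}F\ge\E_{\bV}F-\max_{Y^d}\rho_{\bV}$.
\end{enumerate}
\end{Lemma}

\begin{proof}
Nonnegativity is (P1).
The function $h\mapsto\E_{v\in\bV}F(h+v)$ is positive definite, and hence so is $2^{-\lambda\rho_{\bV}}$.
It also follows that, as a function of one variable $x$, the function $\rho_{\bV}$ has the form $a+\sum_\xi a_\xi(1-(-1)^{\xi(x)})$ with $a,a_\xi\ge0$.
Each term is subadditive and minimized at $0$, which proves (a).
For (b), property (P1) gives $\E_{Y^d}F\ge\E_{v\in\bV}\E_{h\in Y^d}F(h+v)=\E_{\bV}F-\E_{Y^d}\rho_{\bV}$.
\end{proof}

The one external result needed for Theorem~\ref{thm:main} is the almost-periodicity theorem of Croot and Sisask~\cite{CS}, in the form given by Schoen and Sisask~\cite[Theorem~3.2]{SS}.
This form follows from~\cite[Theorem~7.4]{CLS} and holds in every characteristic.

\begin{Lemma}\label{lem:ap}
Let $A,S\subseteq H$, where $A$ has density $\alpha>0$, and let $0<\eps<1$.
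There is a subspace $V$ of codimension $O(\eps^{-2}\log^4(2/\eps\alpha))$ such that, for independent $a,a'\in A$ and $v\in V$,
\[|\PP(a+a'+v\in S)-\PP(a+a'\in S)|\le\eps.\]
\end{Lemma}

With $S=A+A$ and $\eps=1/4$, the set $A+A$ contains at least three quarters of a coset of $V$.
This gives Sanders' version of Bogolyubov's lemma~\cite{SandersBR}:
\begin{equation}\label{eq:bog}
A+A+A+A\text{ contains a subspace of codimension }O(\log^4(2/\alpha)).
\end{equation}

The next two lemmas adapt the odd moment and sifting arguments of Kelley and Meka~\cite{KM}; see also~\cite{BS}.

\begin{Lemma}\label{lem:tail}
Let $F:H^d\to[0,1]$ be positive definite with $\E F\ge\tau$.
Suppose that $s\ge2$, $a\ge2^{-s}$ and $\PP(F\le\tau-a)\ge2^{-s}$.
Then $\PP(F\ge\tau+8^{-d}a)\ge2^{-s^*}$.
\end{Lemma}

\begin{proof}
We use induction on the number of variables.
Let $F'$ be the average of $F$ over its last variable.

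Suppose first that $\PP(F'\le\tau-a/4)\ge2^{-s-1}$, which is impossible if $d=1$.
Apply the induction hypothesis to $F'$, with $a/4$ and $s+2$ in place of $a$ and $s$.
It gives many points at which $F'\ge\tau+2\cdot8^{-d}a$.
At each of them, $F\ge\tau+8^{-d}a$ for at least a proportion $8^{-d}a$ of the values of the last variable.

Otherwise, let $g=(F-\tau+a/4)1_{\{F'>\tau-a/4\}}$.
Then $|g|\le1$ and $\PP(g\le-3a/4)\ge2^{-s-1}$.
Moreover, $g$ is positive definite in the last variable, so $\E g^p\ge0$ for all positive integers $p$.
For an odd $p\in[s+2,s+4]$ we get
\[\E\max(g,0)^p\ge2^{-s-1}(3a/4)^p\ge2(3a/8)^p.\]
Thus, with probability at least $(3a/8)^p$, we have $g\ge3a/8$ and hence $F\ge\tau+a/8$.

The first case occurs fewer than $d$ times before we reach the second, so the final probability is at least $2^{-O((s+d)^2)}$.
\end{proof}

\begin{Lemma}\label{lem:sift}
Let $f=\E_A(1_A*1_A)$, where $A$ is a random subset of $H$ with any distribution.
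Suppose that $s\ge2$, $\sigma\ge2^{-s}$ and $\PP(f\ge\sigma)\ge2^{-s}$.
For every $0<\eps<1/4$ there is a subspace $V$ of codimension at most $(s/\eps)^{O(1)}$ with $\E_Vf\ge(1-4\eps)\sigma$.
\end{Lemma}

\begin{proof}
Put $p=\lceil(s+\log(1/\eps))/\eps\rceil$, $\mu=\E f^p$ and $S=\{f<(1-\eps)\sigma\}$.
Then $\mu\ge2^{-s}\sigma^p$ and $\E(f^p1_S)\le(1-\eps)^p\sigma^p\le\eps\mu$.

Take $p$ independent copies of $A$, translate them independently and uniformly, and let $A'$ be their intersection.
Then $\E_{A'}(1_{A'}*1_{A'})=f^p$.
Writing $\alpha$ for the density of $A'$, we obtain
\[\E_{A'}\Big(\alpha^2\big(2\eps-\PP_{a,a'\in A'}(a+a'\in S)\big)\Big)=2\eps\mu-\E(f^p1_S)\ge\eps\mu.\]
So some $A'$ has $\alpha^2\ge\mu/2$ and $\PP(a+a'\in S)\le2\eps$.
Lemma~\ref{lem:ap} gives a subspace $V$ of the required codimension such that $S$ has density at most $3\eps$ in some coset of $V$.
The average of $f$ on that coset is at least $(1-4\eps)\sigma$, and (P1) completes the proof.
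\end{proof}

Finally, we show that a gauge with large mean is large everywhere on $Y^d$ for some subspace $Y$.
The difficulty is that the same vector may be used in several variables.
We deal with such repetitions in stages, in the spirit of Brauer's diagonalization argument~\cite{Brauer}.

\begin{Lemma}\label{lem:diag}
For every integer $s\ge2$ there is $N\le s^*$ with the following property.
If $\Psi$ is a gauge on $H^d$ with $\E\Psi\ge2^{-s}$, then every $N$-dimensional subspace of $H$ contains an $s$-dimensional subspace $Y$ such that $\Psi\ge2^{-s^*}$ on $Y^d$.
\end{Lemma}

\begin{proof}
Put $N_0=s$ and $s_d=0$, and for $1\le j\le d$ define
\[\kappa_j=2^{d+4}sN_{j-1}^d,\qquad N_j=\kappa_jN_{j-1},\qquad s_{j-1}=\kappa_j+d\kappa_j^ds_j.\]
Then $N=N_d$ and $s_0$ are at most $s^*$.
For $j=d,d-1,\dots,0$, we find linearly independent vectors $w_1,\dots,w_{N_j}$ in the given subspace such that
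\begin{equation}\label{eq:stage}
\Psi(w_{i_1},\dots,w_{i_d})\ge2^{-s_j}\quad\text{whenever }|\{i_1,\dots,i_d\}|>j.
\end{equation}
For $j=d$ any basis will do.
For $j=0$, let $Y$ be the span of the $w_i$.
Each element of $Y$ is a nonempty sum of at most $s$ of them (write $0=w_1+w_1$), so \eqref{eq:gauge} gives $\Psi\ge2^{-s^ds_0}$ on $Y^d$, as required.

It remains to pass from $j$ to $j-1$.
Write $r=N_{j-1}$ and $\kappa=\kappa_j$, and split the $w_i$ into $r$ blocks of size $\kappa$.
Let $X_b$ be the span of block $b$, and identify its elements with subsets of the block.
Consider variables $y_b,e_{b,1},\dots,e_{b,d}\in X_b$ for $b\in[r]$.
For each map $\pi:[d]\to[r]$ that takes exactly $j$ values, put $\Psi_\pi(y,e)=\Psi(x_1,\dots,x_d)$, where
\[x_i=\begin{cases}y_{\pi(i)},&\text{if }\pi(i)\notin\{\pi(1),\dots,\pi(i-1)\},\\ e_{\pi(i),i},&\text{otherwise.}\end{cases}\]
No variable occurs twice, so $\Psi_\pi$ is positive definite, and its mean is at least $2^{-s}$ by (P1).
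By (P2), the product $Q=\prod_\pi\Psi_\pi$ has mean at least $\gamma=2^{-sr^d}$.

For random $e$, the size of $S_b=\bigcap_ie_{b,i}$ is binomial with mean $16sr^d$.
By Chernoff's inequality, the probability that some $S_b$ has size less than $8sr^d$ is at most $r\gamma^2\le\gamma/2$.
We can therefore fix $e$ so that $\E_yQ\ge\gamma/2$ and $|S_b|\ge8sr^d$ for all $b$.
By (P1), we still have $\E_yQ\ge\gamma/2$ when each $y_b$ ranges only over the subsets of $S_b$.
The probability that some $y_b$ is zero is then at most $r\gamma^8\le\gamma/4$.
Hence there are nonzero $y_b\subseteq S_b$ such that $\Psi_\pi(y,e)\ge Q(y,e)\ge\gamma/4\ge2^{-\kappa}$ for every $\pi$.

We claim that $y_1,\dots,y_r$ satisfy \eqref{eq:stage} for $j-1$.
A tuple with more than $j$ distinct indices expands into at most $\kappa^d$ tuples covered by \eqref{eq:stage}, so its value is at least $2^{-\kappa^ds_j}$.
For a map $\pi$ with exactly $j$ values, start from the tuple defining $\Psi_\pi(y,e)$ and replace the entries $e_{\pi(i),i}\ne y_{\pi(i)}$ by $y_{\pi(i)}$ one at a time.
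By \eqref{eq:gauge}, each replacement multiplies the value by at least $\Psi(x')$, where $x'$ is the current tuple with $e_{\pi(i),i}+y_{\pi(i)}$ in position $i$.
This entry is disjoint from $y_{\pi(i)}$, which occurs in an earlier position.
The entries of $x'$ are nonzero and come from $j$ blocks, so $x'$ expands into at most $\kappa^d$ tuples with more than $j$ distinct indices.
Thus $\Psi(x')\ge2^{-\kappa^ds_j}$, and $\Psi(y_{\pi(1)},\dots,y_{\pi(d)})\ge2^{-s_{j-1}}$.
\end{proof}

\section{Main result}\label{sec3}

Let $G,B,Z,d,m,L$ be as in Proposition~\ref{prop:key}.
For $h\in G^d$ and a subspace $W\le G$, define
\[\Phi(h)=\PP_{x\in G}\big(x+\spn{h_1,\dots,h_d}\subseteq B\big),\qquad\Theta(W)=\E_{W^d}\Phi.\]
We look for a subspace $W$ such that $\Phi$ rarely vanishes on $W^d$.
If $W$ fails, then Lemma~\ref{lem:local} finds a much smaller subspace $V\le W$ on which $\Theta$ is larger.
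Iterating this directly would lose a power of the dimension at each step.
We therefore keep a dense family of subspaces $W$.
Lemma~\ref{lem:translate} uses $V$ to modify their generators, and produces a new family with larger $\Theta$.
The losses in the dimension and in the logarithm of the density of the family are only additive.

As a function of $h_i$, we have $\Phi=1_A*1_A$ with $A=\{x:x+\spn{h_l:l\ne i}\subseteq B\}$.
So $\Phi$ is positive definite.
Its restriction to $h_i\in W$ has the form required by Lemma~\ref{lem:sift}, with the random set $(A+x)\cap W$ for uniform $x\in G$.
By (P1), the average of $1_A*1_A$ over $W$ is at least the square of the density of $A$.
Using this $d$ times, together with convexity, we see that every subspace $W$ satisfies
\[\Theta(W)\ge\tau_0:=2^{-2^dL}.\]
We use Lemma~\ref{lem:defect} with $F=\Phi$, and write $\rho_V$ for $\rho_{V^d}$.
Put
\[c=8^{-d-1},\qquad M=2^{d+2}L,\qquad\lambda=2^{M/2}=\tau_0^{-2},\]
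and note that $2^{d-M}\le1/\lambda$.
We may assume that $L\ge(2d)^{C_0d}$ for a large absolute constant $C_0$, since increasing $L$ to this value only changes the constant in Proposition~\ref{prop:key}.
Then each of the quantities $L^*$ below satisfies
\begin{equation}\label{eq:small}
L^*\le2^L\qquad\text{and}\qquad L^*/\lambda\le c\tau_0.
\end{equation}

\begin{Lemma}\label{lem:local}
There is an integer $2\le s\le L^*$ with the following property.
Suppose that $\dim W\ge s$, that $\Theta(W)\ge\tau\ge\tau_0$, and that $\Phi$ vanishes on at least a proportion $2^{-dm-1}$ of $W^d$.
Then $W$ has an $M$-dimensional subspace $V$ such that
\[\Theta(V)\ge(1+2c)\tau\qquad\text{and}\qquad\E_{W^d}2^{-\lambda\rho_V}\ge2^{-s}.\]
\end{Lemma}

\begin{proof}
Let $X_1,\dots,X_d$ be the images of independent uniformly random linear maps $\phi_i:\F_2^{M+1}\to W$.
We first show that
\begin{equation}\label{eq:box}
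\PP\big(\E_{X_1\times\dots\times X_d}\Phi\ge(1+3c)\tau\big)\ge2^{-L^*}.
\end{equation}
Lemma~\ref{lem:tail} with $a=\tau$ shows that a random $h\in W^d$ has $\Phi(h)\ge(1+8c)\tau$ with probability at least $2^{-L^*}$.
We replace the $h_i$ by the $X_i$ one at a time, using $\eps=c/(2d)$.
Suppose that the average of $\Phi$ over $X_1\times\dots\times X_{i-1}\times\{h_i\}\times\dots\times\{h_d\}$ is at least $\sigma\ge\tau$ with probability at least $2^{-u}$, where $u\ge M$.
Regard this average as a function $f$ of $h_i\in W$.
With probability at least $2^{-u-1}$ over the other choices, we have $\PP(f\ge\sigma)\ge2^{-u-1}$.
Lemma~\ref{lem:sift} then gives a subspace of $W$ of codimension at most $u^{O(d)}$ on which $f$ has mean at least $(1-4\eps)\sigma$.
This subspace contains $X_i$ with probability at least $2^{-u^{O(d)}}$, and in that case $\E_{X_i}f\ge(1-4\eps)\sigma$ by (P1).
Since $(1-4\eps)^d(1+8c)\ge1+3c$, we reach \eqref{eq:box} after $d$ steps.

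Fix an outcome counted in \eqref{eq:box}, and choose independent random bases of $\F_2^{M+1}$, one for each $i$.
Let $V_i$ be the image under $\phi_i$ of the hyperplane spanned by the first $M$ basis vectors, and let $h_i$ be the image of the last one.
A random vector outside this random hyperplane is a uniform nonzero vector.
So is a random vector inside it, conditioned on being nonzero.
Hence $\bV=V_1\times\dots\times V_d$ satisfies $\E\rho_{\bV}(h)\le d2^{-M}\le1/\lambda$.
Thus some choice of bases gives $\rho_{\bV}(h)\le1/\lambda$, and $\E_{\bV}\Phi\ge(1+3c)\tau$ by (P1).
There are at most $2^{d(M+1)^2}$ choices of bases, so one fixed choice has both properties with probability at least $2^{-L^*}$ over the $\phi_i$.
For this choice, $h$ is uniform in $W^d$ and independent of $\bV$.
We can therefore fix $\bV$ so that
\[\E_{\bV}\Phi\ge(1+3c)\tau\qquad\text{and}\qquad\E_{W^d}2^{-\lambda\rho_{\bV}}\ge2^{-L^*}.\]

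By Lemma~\ref{lem:diag}, there is $N\le L^*$ such that every $N$-dimensional subspace of $W$ contains an $(M+d)$-dimensional subspace $Y$ with $\rho_{\bV}\le L^*/\lambda$ on $Y^d$.
By \eqref{eq:small} and Lemma~\ref{lem:defect}(b), such a subspace has $\Theta(Y)\ge(1+2c)\tau$.
We take $s\ge N$.
Averaging over the $N$-dimensional subspaces shows that at least a proportion $2^{-N^2}$ of the $(M+d)$-dimensional subspaces $Y\le W$ have $\Theta(Y)\ge(1+2c)\tau$.

For such a $Y$, choose a random basis $v_1,\dots,v_M,h_1,\dots,h_d$, put $V=\spn{v_1,\dots,v_M}$, and let $z\in V^d$ be random.
Then $h+z$ is a uniform linearly independent $d$-tuple in $Y$.
So is $z$, conditioned on being linearly independent.
Hence $\E\rho_V(h)\le2^{d-M}\le1/\lambda$, and some basis has $\rho_V(h)\le1/\lambda$.
Also $\Theta(V)\ge\Theta(Y)$ by (P1).
A random tuple in $W^{M+d}$ is linearly independent with probability at least $1/4$, and $Y$ has at most $2^{(M+d)^2}$ bases.
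So at least a proportion $2^{-L^*}$ of all $(v,h)\in W^M\times W^d$ are linearly independent and satisfy $\Theta(V)\ge(1+2c)\tau$ and $\rho_V(h)\le1/\lambda$.
Fixing a suitable $v$ proves the lemma.
\end{proof}

Put $\eta=2^{-m-3}$.
Call $(w_1,\dots,w_j)\in G^j$ \emph{clean} if it is linearly independent and $Z$ has density at most $2\eta$ in $w_i+\spn{w_1,\dots,w_{i-1}}$ for every $i\le j$.
Clean tuples are easy to extend.
\begin{enumerate}
\item[(E)] Let $(w_1,\dots,w_j)$ be clean, and let $Y$ be a nonempty union of cosets of a subspace of codimension at most $K-j-2$.
Then $(w_1,\dots,w_j,y)$ is clean for at least a quarter of the $y\in Y$.
\end{enumerate}
Indeed, $Z$ has density at most $\eta$ in every translate of $Y$, so by Markov's inequality at most half of the $y$ violate the density condition.
Since $0\in Z$, the hypothesis on $Z$ forces $\dim G>K$.
Hence $|Y|\ge2^{j+2}$, and at most a quarter of the $y$ lie in $\spn{w_1,\dots,w_j}$.

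The next lemma is the main step.
It turns tuples on whose span a gauge is large \emph{on average} into slightly shorter tuples on which it is large for \emph{every} choice of $d$ entries.
The loss in density does not depend on the density that we start with.

\begin{Lemma}\label{lem:translate}
Let $\Psi$ be a gauge on $G^d$, let $s,D\ge2$, and let $J,J'$ be positive integers with $J-J'\ge9^ds+d\log J$.
Put $D'=D+3J^{d+2}$, and assume that $K\ge C_1(D')^4$ for a sufficiently large absolute constant $C_1$.
Suppose that at least a proportion $2^{-D}$ of the tuples $w\in G^J$ satisfy $\E_{\spn{w}^d}\Psi\ge2^{-s}$.
Then at least a proportion $2^{-D'}$ of the tuples $w\in G^{J'}$ are clean and satisfy
\[\Psi(w_{i_1},\dots,w_{i_d})\ge2^{-9^ds}\qquad\text{for all }i_1<\dots<i_d.\]
\end{Lemma}

\begin{proof}
Put $s_a=9^as$.
For $0\le a\le d$, let $\Psi(x_1,\dots,x_a;W)$ denote the average of $\Psi(x_1,\dots,x_d)$ over $x_{a+1},\dots,x_d\in W$.
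For $w\in G^J$, write $W_j=\spn{w_{j+1},\dots,w_J}$, and let $w_I$ list the entries indexed by $I$ in increasing order of index.
Let $\mathcal{F}_j$ be the set of $w\in G^J$ such that $(w_1,\dots,w_j)$ is clean and
\begin{equation}\label{eq:inv}
\Psi(w_I;W_j)\ge2^{-s_{|I|}}\qquad\text{for all }I\subseteq[j]\text{ with }|I|\le d.
\end{equation}
By assumption, $\mathcal{F}_0$ has density at least $2^{-D}$.
We show inductively that $|\mathcal{F}_{j+1}|\ge2^{-3J^{d+1}}|\mathcal{F}_j|$ for $j<J'$.
The lemma then follows by projecting $\mathcal{F}_{J'}$ onto the first $J'$ coordinates.

Let $w\in\mathcal{F}_j$.
For each of the at most $J^{d-1}$ sets $I\subseteq[j]$ with $|I|<d$, let $S_I\subseteq\F_2^{J-j}$ consist of the coefficient vectors of those linear combinations $x$ of $w_{j+1},\dots,w_J$ for which $\Psi(w_I,x;W_j)\ge2^{-s_{|I|}-1}$.
By \eqref{eq:inv}, the set $S_I$ has density at least $2^{-s_{|I|}-1}\ge2^{-s_d}$, so fewer than $2^{s_d}$ linear hyperplanes contain it.
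Since $2^{J-j}-1\ge J^{d-1}2^{s_d}$, some linear hyperplane contains none of the $S_I$.
Make an invertible linear change of $(w_{j+1},\dots,w_J)$ after which this hyperplane corresponds to $w_{j+2},\dots,w_J$.
The new tuple still lies in $\mathcal{F}_j$, because $W_j$ is unchanged.
For each $I$ as above there is now $u_I\in W_{j+1}$ with
\begin{equation}\label{eq:shift}
\Psi(w_I,w_{j+1}+u_I;W_{j+1})\ge\Psi(w_I,w_{j+1}+u_I;W_j)\ge2^{-s_{|I|}-1},
\end{equation}
where the first inequality is (P1).
There are at most $2^{J^2}$ linear changes, and at most $2^{J^d}$ choices for the coefficients of all the $u_I$ in terms of $w_{j+2},\dots,w_J$.
So there is $\mathcal{F}'\subseteq\mathcal{F}_j$, with $|\mathcal{F}'|\ge2^{-J^2-J^d}|\mathcal{F}_j|$, on which \eqref{eq:shift} holds with one fixed choice of coefficients.

Fix all coordinates except the $(j+1)$st, and let $Y\subseteq G$ be the corresponding fiber of $\mathcal{F}'$.
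We keep only the fibers whose density is at least half that of $\mathcal{F}'$.
They contain at least half of $\mathcal{F}'$, and each has density at least $2^{-D'}$.
On such a fiber, the subspace $W_{j+1}$, the vectors $u_I$, and the one-variable gauges $\psi_I(x)=\Psi(w_I,x;W_{j+1})$ are all fixed.
Pick $y_0\in Y$, take a subspace $U\subseteq Y+Y+Y+Y$ of codimension $O((D')^4)$ from \eqref{eq:bog}, and put
\[Y'=y_0+Y+U.\]
Every $y\in Y'$ is a sum $y_1+\dots+y_6$ of elements of $Y$.
Six copies of $u_I$ cancel, so \eqref{eq:gauge} and \eqref{eq:shift} give
\[\psi_I(y)\ge\prod_{l=1}^6\psi_I(y_l+u_I)\ge2^{-6(s_{|I|}+1)}\ge2^{-s_{|I|+1}}.\]
Hence, with $y$ as the $(j+1)$st coordinate, condition \eqref{eq:inv} for $j+1$ holds for all index sets containing $j+1$.
It also holds for $I\subseteq[j]$, since (P1) gives
\[\Psi(w_I;W_{j+1})\ge\Psi(w_I;W_{j+1}+\spn{y_0})\ge2^{-s_{|I|}}.\]
By (E), at least $|Y'|/4\ge|Y|/4$ of these $y$ make $(w_1,\dots,w_j,y)$ clean.
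Summing over the fibers, we get $|\mathcal{F}_{j+1}|\ge|\mathcal{F}'|/8\ge2^{-3J^{d+1}}|\mathcal{F}_j|$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:key}]
Suppose that the required subspace does not exist.
Take $s$ from Lemma~\ref{lem:local}, and put $T=2^dL/c+1$ and $\ell=M+9^ds+dL$.
For $0\le i\le T$, define
\[J_i=(T+1-i)\ell,\qquad\tau_i=(1+c)^i\tau_0,\qquad D_i=4(i+1)J_0^{d+2}.\]
Both $J_0$ and $D_T$ are at most $L^*$.
So $\log J_0\le L$ by \eqref{eq:small}, and $K\ge C_1D_T^4$ if the constant in the proposition is large enough.
We claim that, for each $i\le T$, at least a proportion $2^{-D_i}$ of the tuples $w\in G^{J_i}$ are clean and satisfy $\Theta(\spn{w})\ge\tau_i$.
Since $\tau_T>1$, this is a contradiction.

For $i=0$, apply (E) repeatedly with $Y=G$ and recall that $\Theta\ge\tau_0$.
Assume the claim for some $i<T$, let $w$ be one of the tuples it provides, and put $W=\spn{w}$.
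As $w$ is clean, $Z$ has density at most $2\eta+2^{-J_i}\le3\eta$ in $W$.
Suppose that $\Phi$ vanishes on less than a proportion $2^{-dm-1}$ of $W^d$, and take a random linear map $\F_2^m\to W$.
The probability that it sends some nonzero vector into $Z$, or some linearly independent $d$-tuple to a zero of $\Phi$, is at most $3\eta2^m+1/2<1$.
A map that does neither is injective, because $0\in Z$, and its image is a subspace of the kind we assumed not to exist.

So Lemma~\ref{lem:local} applies to $W$ with $\tau=\tau_i$, and gives a subspace $V\le W$.
Replace $w$ by a basis of $W$ whose first $M$ vectors span $V$.
At most $2^{J_0^2}$ tuples $w$ lead to the same basis.
The function $\rho_V$ depends on its arguments only modulo $V$, so the mean of $2^{-\lambda\rho_V}$ is unchanged when $W$ is replaced by the span of the other $J_i-M$ basis vectors.
By averaging, we can fix the first $M$ vectors.
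We obtain a single $V$, with $\Theta(V)\ge(1+2c)\tau_i$, such that the gauge $\Psi=2^{-\lambda\rho_V}$ satisfies the hypotheses of Lemma~\ref{lem:translate} with
\[J=J_i-M,\qquad J'=J_{i+1},\qquad D=D_i+J_0^2.\]
Here $D'\le D_{i+1}$.
Thus at least a proportion $2^{-D_{i+1}}$ of the tuples $w\in G^{J_{i+1}}$ are clean and satisfy
\begin{equation}\label{eq:gen}
\rho_V(w_{j_1},\dots,w_{j_d})\le9^ds/\lambda
\end{equation}
for all $j_1<\dots<j_d$.

Since $\Phi(h)$ depends only on $\spn{h_1,\dots,h_d}$, the function $\rho_V$ is invariant under invertible linear changes of its $d$ arguments.
So \eqref{eq:gen} holds for distinct indices in any order.
If some indices repeat, such a change turns the extra copies into zeros, and by Lemma~\ref{lem:defect}(a) replacing these zeros by unused entries of $w$ does not decrease $\rho_V$.
Hence \eqref{eq:gen} holds for all indices.
By subadditivity and \eqref{eq:small}, we have $\rho_V\le J_0^d9^ds/\lambda\le c\tau_0$ on $\spn{w}^d$.
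Lemma~\ref{lem:defect}(b) now gives $\Theta(\spn{w})\ge(1+2c)\tau_i-c\tau_0\ge\tau_{i+1}$, which proves the claim.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Put $d=t-1$, $m=R_2(t-1;k)$, $\delta=2^{-m-4}/k$ and $L=k(m+k+4)$, and take $K$ from Proposition~\ref{prop:key}.
We show that $R_2(t;k)\le n$, where $n=(k+1)K+m+4$.
Let $A_1,\dots,A_k$ be the color classes of a coloring of $\F_2^n\setminus\{0\}$.

Start with $G=\F_2^n$ and with all colors unmarked.
As long as some unmarked color has density at least $\delta$ in an affine subspace $x+G'$ of $G$ of codimension at most $K$, mark this color and replace $G$ by $G'$.
After at most $k$ steps the process stops, with $\dim G\ge K+m+4$.
Let $Z\subseteq G$ consist of $0$ and the vectors with unmarked colors.
In every affine subspace of $G$ of codimension at most $K$, the density of $Z$ is at most $k\delta+2^{-m-4}=2^{-m-3}$.

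By averaging, each marked color $i$ has density at least $\delta$ in some coset of the final subspace $G$.
Choose $y_i$ in this coset, independently and at random.
The set
\[B=\{x\in G:x+y_i\in A_i\text{ for every marked }i\}\]
has expected density at least $\delta^k\ge2^{-L}$ in $G$, and we fix a choice with at least this density.

Let $W$ be the subspace given by Proposition~\ref{prop:key}.
As $\dim W=m$, it contains a monochromatic $(t-1)$-dimensional subspace $U$.
Its color $i$ is marked, because $W\cap Z=\{0\}$.
There is $x$ with $x+U\subseteq B$, and then $x+y_i+U\subseteq A_i$.
In particular $x+y_i\notin U$, so $U\cup(x+y_i+U)$ is a monochromatic $t$-dimensional subspace.

We have shown that $kR_2(t;k)\le(kR_2(t-1;k))^{t^{Ct}}$ for an absolute constant $C$.
Since $R_2(1;k)=1$ and $\prod_{j=2}^tj^{Cj}\le t^{Ct^2}$, the theorem follows.
\end{proof}

\section{Conclusion}\label{sec4}

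Theorem~\ref{thm:main} shows that $R_2(t;k)$ is polynomial in $k$, but it does not determine the exponent.
For $t=2$ the bound $O(k\log k)$ remains stronger, and we have not been able to prove a bound of that quality for any $t\ge3$.

\begin{Question}
Is $R_2(t;k)=k^{1+o(1)}$ for every fixed $t\ge3$?
\end{Question}

For two colors, the upper and lower bounds are now roughly one exponential apart.

\begin{Question}
Is $R_2(t;2)\le2^{t^{O(1)}}$?
\end{Question}

Our proof uses characteristic two in an essential way, since it needs $\Phi$ both to be positive definite and to depend only on the span of its arguments.
However, a cruder version of the last step works over $\F_3$.
It shows that $R_3(t;k)$ is bounded by a tower whose height depends only on $t$, as asked in~\cite[Question~4.2]{BK}.

\begin{Proposition}
Let $t,k\ge2$ and $m=R_3(t-1;k)$.
Then $R_3(t;k)\le(m+k)(2k\cdot14^m)^{k+1}$.
Consequently, $R_3(t;k)\le\mathrm{twr}_{O(t)}(k)$.
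\end{Proposition}

\begin{proof}
We use the following fact~\cite[Lemma~1.10(c) and Theorem~1.11]{FY}: if $B\subseteq\F_3^n$ has density $\beta$, then a random affine map $\F_3^m\to\F_3^n$ has its image in $B$ with probability at least $\beta^{14^m}$.

Put $P=2k\cdot14^m$, $n=(m+k)P^{k+1}$ and $\delta_j=(3^m(k+1))^{-P^j}$.
View the color classes as sets $A_i=-A_i$ of nonzero vectors in $\F_3^n$.
For some $0\le j\le k$, no class has density in $[\delta_{j+1},\delta_j)$.
Call a class dense if its density is at least $\delta_j$.
Some intersection $B$ of translates of all the dense classes has density at least $\delta_j^k$, so a random affine map has its image in $B$ with probability at least $\delta_{j+1}^{1/2}$.
Since $3^{-n}\le\delta_{j+1}$, its linear part sends some nonzero vector outside the dense classes with probability less than $3^m(k+1)\delta_{j+1}\le\delta_{j+1}^{1/2}$.
Hence some $m$-dimensional subspace has a translate in $B$ and has all its nonzero vectors in dense classes.
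It contains a monochromatic $(t-1)$-dimensional subspace $U$, of color $i$ say, and $x+U\subseteq A_i$ for some $x$.
Then $-x+U\subseteq A_i$ as well, so $\spn{x}+U$ is monochromatic of dimension $t$.
\end{proof}

We do not know whether $R_q(t;k)$ is polynomial in $k$ for fixed $q>2$ and $t\ge2$.

\end{document}
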